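# The exceptions to Littlewood's conjecture over $\mathbb F_q((1/t))$ have Hausdorff dimension zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every finite field, the exceptional sets for the Littlewood conjecture and for the $t$-adic Littlewood conjecture have Hausdorff dimension zero. This answers a question of Adiceam, Nesharim and Lunnon. The proof over $\mathbb R$ does not carry over. By generalising apwenian sequences, we construct positive-dimensional families of bounded diagonal orbits, which disprove the function field analogue of the Cassels–Swinnerton-Dyer–Margulis conjecture in every dimension and characteristic. We then show that such families repel the orbits arising in Littlewood's problem.

## 1. Introduction

Let $q$ be a power of a prime $p$. Put $F=\mathbb F_q(t)$ and $k=\mathbb F_q((1/t))$, with $|t|=q$. Write $\langle\alpha\rangle$ for the fractional part of $\alpha\in k$. Vectors and matrices carry the maximum norm.

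For $0<\varepsilon\le1$, consider the following sets, where $|\alpha|,|\beta|<1$ and $Q$ ranges over the nonzero polynomials:
$$\Xi(\varepsilon)=\{(\alpha,\beta): |Q|\,|\langle Q\alpha\rangle|\,|\langle Q\beta\rangle|\ge\varepsilon\ \text{ for all }Q\},$$
$$\Xi_t(\varepsilon)=\{\alpha: |Q|\,|\langle t^jQ\alpha\rangle|\ge\varepsilon\ \text{ for all }Q\text{ and all }j\ge0\}.$$
The Littlewood conjecture over $k$ (Davenport–Lewis) says that every $\Xi(\varepsilon)$ is empty. The $t$-adic Littlewood conjecture (de Mathan–Teulié) says the same of $\Xi_t(\varepsilon)$.

### Previous results

Over $\mathbb R$, the corresponding exceptional sets have dimension zero, by Einsiedler–Katok–Lindenstrauss [EKL] and Einsiedler–Kleinbock [EK].

Over $k$, the Littlewood conjecture is open. The $t$-adic conjecture fails in characteristic 3 [ANL] and, following [GR, AB], in every odd characteristic [LS]. For odd $q$, its exceptional set has infinite Hausdorff measure for certain logarithmic gauges [BPZ]. Both exceptional sets are Haar null, but I know of no earlier nontrivial upper bound for their dimension.

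Einsiedler, Lindenstrauss and Mohammadi [ELM] classified the diagonal-invariant measures of positive entropy in positive characteristic. Adiceam, Nesharim and Lunnon [ANL, §1] raised the question of whether this implies that the two exceptional sets have dimension zero.

A related conjecture of Cassels–Swinnerton-Dyer [CS] and Margulis [M] says that bounded diagonal orbits in $\mathrm{SL}_n(\mathbb R)/\mathrm{SL}_n(\mathbb Z)$ are closed when $n\ge3$. Huang and Shi [HS] used $t$-adic counterexamples to disprove its analogue over $k$ for $n=4$ and $p\in\{3,5,7,11\}$.

### New results

**Theorem 1.** *For every $q$ and $\varepsilon$, the sets $\Xi(\varepsilon)$ and $\Xi_t(\varepsilon)$ have upper box dimension zero. Hence the exceptions to the Littlewood conjecture and to the $t$-adic Littlewood conjecture over $\mathbb F_q((1/t))$ form sets of Hausdorff and packing dimension zero.*

**Theorem 2.** *For every $q$ and $n\ge2$ there is a compact set $\Pi\subset\mathbb P^{n-1}(k)$, of Hausdorff dimension $(n-1)/n$, such that any linearly independent linear forms $L_1,\dots,L_n$ with classes in $\Pi$ satisfy*
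$$\inf_{0\ne v\in\mathbb F_q[t]^n}|L_1(v)\cdots L_n(v)|>0 .$$
*For all but countably many choices of the classes, the product is not proportional to a form over $F$, and the associated diagonal orbit in $\mathrm{SL}_n(k)/\mathrm{SL}_n(\mathbb F_q[t])$ is bounded but not closed.*

Theorem 1 does not decide whether $\Xi(\varepsilon)$ is empty.

The proof in [EKL] ends by observing that no diagonal-invariant measure of positive entropy has compact support. The families in Theorem 2 obstruct this step. We show that families of this kind are the only obstruction (§4), and we remove it by a drift argument in the style of Margulis (§§5–6).

Besides standard algebra and ergodic theory, we use two results. Throughout, $A$ is the diagonal subgroup of $\mathrm{SL}_n(k)$.

**Measure rigidity** [ELM, Theorem 1.1]. *Let $n\ge3$ and $k=\mathbb F_q((1/T))$. Consider an $A$-invariant ergodic probability measure on $\mathrm{SL}_n(k)/\mathrm{SL}_n(\mathbb F_q[T])$ with positive entropy for some element of $A$. Then there is a closed subgroup $\Sigma$, with $A/(A\cap\Sigma)$ compact, such that the measure is the average over $A/(A\cap\Sigma)$ of the $\Sigma$-invariant probability measure on a closed orbit $\Sigma x$.*

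**Willis's lemma** [W, Lemma 1]. *If $\phi$ is an automorphism of a totally disconnected locally compact group, there is a compact open subgroup $U$ with $U=U_-U_+$, where $U_\pm=\bigcap_{j\ge0}\phi^{\pm j}(U)$.*

## 2. From apwenian sequences to products of linear forms

A binary sequence with $c_0=1$ is *apwenian* if all its Hankel determinants are odd. Guo, Han and Wu [GHW] show that this holds exactly when $c_i\equiv c_{2i+1}+c_{2i+2}\pmod 2$ for all $i$. Compare also Baum and Sweet [BS].

For $\alpha=\sum c_it^{-i-1}\in\mathbb F_2((1/t))$, the criterion reads $(t(t+1)\alpha)'=\alpha^2+1$. With $L=P+Q\alpha$, it gives
$$(t(t+1)PQ)'+P^2+Q^2=(t(t+1)QL)'+L^2 .$$
The left side is a quadratic form over the subfield $\mathbb F_2(t^2)$. It is nonzero for coprime $P,Q$, as one sees at $t=0$. Hence $|Q||L|\ge1/2$ whenever $|L|<1$.

Thus a single anisotropic form over a subfield controls a continuum of series. To prove Theorem 2, we replace this form by the reduced norm of a division algebra.

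**Proof of Theorem 2.** Put $u=t^n$, $F_0=\mathbb F_q(u)$ and $k_0=\mathbb F_q((1/u))$.

We first find two finite places of $F_0$ that each have only one place of $F$ above them. One is $u=0$. For the other, write $n=p^em$ with $p\nmid m$, and choose $d$ with $m\mid q^d-1$. Let $\pi$ be the minimal polynomial over $\mathbb F_q$ of a generator $\vartheta$ of $\mathbb F_{q^d}^\times$. The binomial $X^m-\vartheta$ is irreducible over $\mathbb F_{q^d}$ [LN, Theorem 3.75]. So $\pi(t^m)$ is irreducible, and $\pi(t^n)$ is a power of an irreducible polynomial. Take the place $\pi(u)$.

Let $D$ be the central division algebra of degree $n$ over $F_0$ with invariants $1/n$ and $-1/n$ at these two places, and $0$ elsewhere. Both $F$ and $k_0$ split $D$. We may therefore regard $D$ as a subalgebra of $M_n(F)=D\otimes_{F_0}F$. By Skolem–Noether there is $h\in\mathrm{GL}_n(k)$ with $h(D\otimes k_0)h^{-1}=M_n(k_0)$.

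Define a $k_0$-linear isomorphism $M:k^n\to M_n(k_0)$ by
$$hv=M(v)\,(1,t,\dots,t^{n-1})^{\mathsf T}.$$
For $\delta\in D$ we have $M(\delta v)=h\delta h^{-1}M(v)$. Counting dimensions gives $F^n=De_1$. Since $M(F^n)$ spans $M_n(k_0)$, the matrix $M(e_1)$ is invertible, and
$$\det M(\delta e_1)=\operatorname{Nrd}(\delta)\det M(e_1).$$
The $\delta$ with $\delta e_1\in\mathbb F_q[t]^n$ form a finitely generated $\mathbb F_q[u]$-module, so their reduced norms have a common denominator. These norms vanish only for $\delta=0$. Hence $|\det M(v)|\ge c>0$ for all nonzero $v\in\mathbb F_q[t]^n$.

Let $L_1,\dots,L_n$ be the rows of $\sigma h$, where $\sigma\in\mathrm{GL}_n(k_0)$. The nonzero terms of $L_i(v)=\sum_j(\sigma M(v))_{ij}t^{j-1}$ have distinct absolute values. So $|L_i(v)|$ is at least the norm of the $i$-th row of $\sigma M(v)$, and
$$\prod_i|L_i(v)|\ge|\det(\sigma M(v))|\ge c\,|\det\sigma| .$$
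Take $\Pi=\mathbb P^{n-1}(k_0)h$. It has the stated dimension because $k_0$ has dimension $1/n$ in $k$.

Scale $L_1$ so that the determinant is one. Mahler's criterion shows that the $A$-orbit is bounded. If it is closed, its stabiliser is cocompact in $A$. The $L_i$ are then eigenvectors of an element of $\mathrm{SL}_n(\mathbb F_q[t])$ with distinct eigenvalues, which allows only countably many classes. By unique factorisation, only countably many classes give a product proportional to a form over $F$. ∎

## 3. Lattices and measures

The rest of the paper proves Theorem 1. Write $[j_1,\dots,j_n]=\operatorname{diag}(t^{j_1},\dots,t^{j_n})$ and $u_{ij}(s)=1+sE_{ij}$. We treat the two conjectures together.

**Case (L).** Let $n=\ell=3$, $\mathcal O=\mathbb F_q[t]$ and $G=\mathrm{SL}_3(k)$. There is one *block* of indices, $\{1,2,3\}$. Let $X$ be the space of unimodular $\mathcal O$-lattices in $k^3$, with base point $\mathcal O^3$. Put
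$$x_{\alpha,\beta}=u_{13}(\alpha)u_{23}(\beta)\mathcal O^3,\qquad a=[1,0,-1],\qquad v=e_2,\qquad J=1.$$

**Case (T).** We restrict scalars, as in [HS]. Let $n=4$, $\ell=2$ and $\mathcal O=\mathbb F_q[T]$, where $T=t+t^{-1}$. Then $k=\mathbb F_q((1/T))$. The blocks are $\{1,2\}$ and $\{3,4\}$, and $G$ is the block-diagonal subgroup of $\mathrm{SL}_4(k)$. It is the centraliser of $J=[1,1,-1,-1]$.

With $\bar P(t)=P(1/t)$ and $c=(t-t^{-1})^{-1}$, put
$$x_\alpha=\{(c(P+Q\alpha),\,cQ,\,\bar P,\,\bar Q):P,Q\in\mathbb F_q[t^{\pm1}]\},\qquad a=[1,0,-1,0],\qquad v=(c,0,1,0).$$
Each $x_\alpha$ is a unimodular $\mathcal O$-lattice fixed by $J$, and $ax_\alpha=x_{t\alpha}$. Let $X=Gx_0$, with base point $x_0$.

If $x$ and $\gamma x$ are fixed by $J$ and $\gamma$ is close to $1$, then $\gamma$ commutes with $J$, because stabilisers are discrete. So $G$-orbits are open in the closed set of $J$-fixed lattices. Hence $X$ is closed in $\mathrm{SL}_4(k)/\mathrm{SL}_4(\mathcal O)$.

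In both cases $X=G/\Gamma$, where $\Gamma$ is the stabiliser of the base point. Restriction to any block embeds $\Gamma$ in $\mathrm{GL}_\ell(F)$.

### A measure of positive entropy

Let $\mathcal K\subset X$ be the compact set of lattices with no nonzero vector shorter than $\varepsilon/q$. Then
$$\begin{aligned}
[j_1,j_2,-j_1-j_2]\,x_{\alpha,\beta}&\in\mathcal K&&\text{for }(\alpha,\beta)\in\Xi(\varepsilon),\ j_1,j_2\ge0,\\
[r,-r,0,0]\,a^jx_\alpha&\in\mathcal K&&\text{for }\alpha\in\Xi_t(\varepsilon),\ r,j\ge0 .
\end{aligned}\tag{1}$$
For the first line, multiply the three coordinates of a vector. For the second, a short vector has $|\bar P|,|\bar Q|<1$, so $P$ and $Q$ are polynomials, and we multiply the first two coordinates. In both lines, vectors with denominator $Q=0$ are plainly not short.

Let $K_m=\{\gamma\in G:\|\gamma-1\|\le q^{-m}\}$. Fix $m\ge3$ such that $q^{-m}<\varepsilon/q$ and $\gamma\mapsto\gamma x$ is injective on $K_{m-2}$ for all $x\in\mathcal K$. Let $\mathcal P$ be the finite clopen partition of $\mathcal K$ into $K_m$-orbits.

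The *name* of $x$ on an interval $I\ni0$ is the sequence of atoms containing $a^jx$ for $j\in I$. By injectivity and induction, if $x$ and $x'$ have the same name on $I$, then
$$x'=\gamma x\quad\text{with}\quad a^j\gamma a^{-j}\in K_m\ \text{ for all }j\in I.\tag{2}$$
In particular, two points have the same name on $\mathbb Z$ exactly when they differ by an element of $A\cap K_m$.

**Assume from now on that Theorem 1 fails for $\varepsilon$.** By (2), two parameters within $q^{-m}$ of each other whose lattices have the same name on $\{0,\dots,N\}$ are within $q^{-m-N}$. So the number of names grows exponentially.

Apply the variational principle to the coding of the closure of the forward $a$-orbits. We obtain an $a$-invariant ergodic probability measure $\mu$ on this closure with $\mathsf h_\mu(a,\mathcal P)>0$. Its support $Y$ satisfies $aY=Y$, and every lattice in $Y$ contains $v$. By (1) and $aY=Y$:

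- in case (L), $[j_1,j_2,-j_1-j_2]Y\subset\mathcal K$ for all $j_1\in\mathbb Z$ and $j_2\ge0$;
- in case (T), $[r,-r,0,0]Y\subset\mathcal K$ for all $r\ge0$.

**Lemma 3.** *There is $g=[j_1,\dots,j_n]\in A$, with distinct exponents in each block, such that $a,g,J$ generate a cocompact subgroup of $A$, the measures $\mu_r=g^r_*\mu$ $(r\ge0)$ are supported in $\mathcal K$, and the following holds.*

*Fix a block and an integer $N$. Let $u=u_{ii'}$, where $i$ and $i'$ carry the largest and smallest exponents of $g$ in the block. There are almost surely distinct random elements $s_1,\dots,s_N$ of $\{|s|<1\}$, not depending on $r$, and for each $r$ there are random lattices*
$$x_\nu=\delta_\nu w_\nu u(s_\nu)x\in\operatorname{supp}\mu_r\qquad(1\le\nu\le N),$$
*with $x\in X$ random, $\delta_\nu\in A\cap K_1$, and $w_\nu\in K_1$ commuting with $u(k)$, such that:*

*(a) $\Pr(x_1,\dots,x_N\in E)\ge\mu_r(E)^N$ for every Borel set $E$;*

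*(b) either all $w_\nu=1$, or we are in case (L), $\|w_\nu-1\|\le q^{-3r}$, and $t^re_2\in x_\nu$.*

*Proof.* Let $\mu^x$ be the conditional measure of $\mu$ given the name of $x$ at times $j\le0$. Since $\mu$ is ergodic and $\mathsf h_\mu(a,\mathcal P)>0$, almost every $\mu^x$ gives mass zero to each name on $\mathbb Z$.

A $\mu^x$-typical point is $\gamma x$, where $\gamma$ satisfies (2) for $j\le0$. The vector $\gamma v-v$ belongs to $\gamma x$ and is shorter than $\varepsilon/q$, so $\gamma v=v$. It follows that, for some $\delta\in A\cap K_m$,
$$\gamma=\delta\,u_{13}(s')u_{23}(s)\ \text{ in case (L)},\qquad \gamma=\delta\,u_{12}(s)\ \text{ in case (T)}.$$

In each case below we draw a point from $\mu$, and then $N$ independent points from a conditional measure at that point. We apply $b^r$ to all of them, where $b\in g\langle a,J\rangle$ commutes with $u(k)$. Since $b^r_*\mu=\mu_r$, property (a) is Jensen's inequality.

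*Case (T).* Take $g=[1,-1,1,-1]$. For the first block use $\mu^x$ and $b=[0,0,2,-2]=ga^{-2}J$. For the second block, condition on times $j\ge0$ instead, which gives $\gamma=\delta u_{34}(s)$, and use $b=[2,-2,0,0]=ga^2J^{-1}$. The $s_\nu$ are distinct because the names on $\mathbb Z$ are distinct.

*Case (L).* Let $H=Au_{13}(k)\cap K_m$ and $\Omega=\{x:\mu^x(Hx)>0\}$. We have $a^{-1}Ha\subset H$, and $\mu^{ax}$ is the image under $a$ of a normalised restriction of $\mu^x$. So $a^{-1}\Omega\subset\Omega$ up to a null set, and $\mu(\Omega)$ is $0$ or $1$.

If $\mu(\Omega)=1$, sample from the normalised restriction of $\mu^x$ to $Hx$. These measures again disintegrate $\mu$. Take $b=[-1,2,-1]$ and $g=ba^4=[3,2,-5]$. Then $u=u_{13}$ and $w_\nu=1$, and the $s_\nu$ are distinct as before.

If $\mu(\Omega)=0$, sample from $\mu^x$. The samples lie in distinct $H$-orbits, so their $u_{23}$-coordinates are distinct. Take $b=[-2,1,1]$ and $g=ba^2=[0,1,-1]$. Then $u=u_{23}$ and $w_\nu=u_{13}(t^{-3r}s'_\nu)$. ∎

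Let $\mu_\infty$ be a weak limit of the averages $\frac1L\sum_{r<L}\mu_r$. It is supported in $\mathcal K$ and invariant under $a$, $g$ and $J$.

On $Y$, the partitions $\mathcal P$ and $g^{-r}\mathcal P$ generate the same $a$-invariant factor, namely the quotient by $A\cap K_m$. Hence $\mathsf h_{\mu_r}(a,\mathcal P)=\mathsf h_\mu(a,\mathcal P)$. Entropy with respect to a clopen partition is affine and upper semicontinuous, so
$$\mathsf h_{\mu_\infty}(a)>0.\tag{3}$$

## 4. Positive entropy forces an apwenian set

Choose an infinite closed subfield $k_B\subset k$ for each block $B$. Let $\mathcal Z$ be the set of invertible block-diagonal matrices in which every row of block $B$ is a scalar multiple of a row over $k_B$.

Given an invertible block-diagonal matrix $h$, call the sets $\mathcal Zh\gamma$, for $\gamma\in\Gamma$, *sheets*. We call the $A$-invariant set
$$Z=(\mathcal Zh\cap G)\Gamma/\Gamma$$
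an *apwenian set* if it is compact and every compact subset of $G$ meets only finitely many sheets.

**Proposition 4.** *There is a countable family of apwenian sets such that every compactly supported $A$-invariant ergodic measure on $X$ with positive entropy is carried by one of them.*

*Proof.* Take $\Sigma$ and $x=y\Gamma$ from measure rigidity, and put $A'=A\cap\Sigma$. The orbit $\Sigma x$ lies in the support of the measure, so it is a compact subset of $X$.

We may replace $\Sigma$ by any open subgroup containing $A'$. Indeed, such a subgroup has finitely many orbits on $\Sigma x$, all compact, and by ergodicity the $A$-saturation of one of them has full measure. In particular we may assume $\Sigma\subset G$.

For $i\ne j$ in the same block, let $V_{ij}=\{s:u_{ij}(s)\in\Sigma\}$. This is a closed additive group, invariant under multiplication by $c_i/c_j$ for all $c\in A'$.

**Step 1: generators.** Apply Willis's lemma to conjugation by an element of $A'$ whose entries have strictly decreasing absolute values. It shows that every element of $\Sigma$ near $1$ is the product of a lower and an upper triangular element of $\Sigma$. The diagonal part of a triangular element of $\Sigma$ is a limit of its $A'$-conjugates, so it lies in $\Sigma$. Thus the three factors in the LDU decomposition of an element of $\Sigma$ near $1$ lie in $\Sigma$. The same holds for any ordering of the indices.

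Each unitriangular $\sigma\in\Sigma$ is a product of elements of the groups $u_{ij}(V_{ij})$. In case (L), suppose that $\sigma$ is upper triangular. Conjugate it by powers $c^e$ of some $c\in A'$ with $|c_1|=|c_2|<|c_3|$, along a subsequence with $(c_1/c_2)^e\to1$. The limit is $u_{12}(\sigma_{12})$. Similarly $u_{23}(\sigma_{23})\in\Sigma$, and the remaining factor lies in $u_{13}(k)$. In case (T), contract one block in the same way while keeping the other.

We may therefore assume that $\Sigma=A'S$, where $S$ is generated by the groups $u_{ij}(V_{ij})$. Put $\Delta=\Gamma\cap y^{-1}\Sigma y$. Then $y\Delta y^{-1}$ is cocompact in $\Sigma$.

**Step 2: all $V_{ij}$ are nonzero.** At least one of them is nonzero, and hence unbounded. Otherwise the measure would live on a compact $A$-orbit and have zero entropy.

Suppose that $V_{ij}=0$ for some $i,j$ in a block $B$. Commutators give
$$V_{i_1i_2}V_{i_2i_3}\subset V_{i_1i_3}\quad\text{for distinct }i_1,i_2,i_3.\tag{4}$$
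So $\Sigma$ preserves the span of $e_j$ and the $e_{i'}$ with $V_{i'j}\neq0$. This is a proper subspace of $k^B$. Hence $\Delta\subset\mathrm{GL}_\ell(F)$ is not absolutely irreducible. Since $\ell$ is prime, either $\Delta$ is reducible over $F$, or its commutant is a field of degree $\ell$ and $\Delta$ is abelian.

In the first case, $\Delta$ preserves a submodule of the base lattice of some rank $e$ with $0<e<n$. It multiplies the wedge product $w$ of a basis by elements of $\mathbb F_q^\times$, so $\Sigma yw$ is bounded. This is impossible, because $A'$ has no nonzero bounded orbit in $\bigwedge^ek^n$.

In the second case, each element of $y\Delta y^{-1}$ has a bounded $\Sigma$-conjugacy class, and is therefore diagonal. Then $\Sigma\subset CA$ for a compact set $C$. This is impossible, because some $V_{i'j'}$ is unbounded.

**Step 3: subfields.** Put $V=V_{ij}$, $V'=V_{ji}$ and $k_0=\{z\in k:zV\subset V\}$. This closed ring contains $z^{\pm1}$ for some $z$ with $0<|z|<1$, so it contains $\mathbb F_p((z))$. Since $k$ is finite over $\mathbb F_p((z))$, the ring $k_0$ is a field.

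For small nonzero $s\in V$ and $s'\in V'$, put $e=1+ss'$. In the coordinates $i,j$,
$$u_{ij}(s)u_{ji}(s')=u_{ji}(s'/e)\operatorname{diag}(e,e^{-1})\,u_{ij}(s/e).$$
Step 1 gives $e^2\in k_0$ and $s/e\in V$.

If $p$ is odd, comparing $s'$ with $-s'$ gives $ss'\in k_0$. If $p=2$, then $s'V$ is a $k_0$-subspace of the quadratic extension $k_0^{1/2}$. It is a proper subspace, by the definition of $k_0$. So $V$ is one-dimensional over $k_0$, and $s/e\in V$ again gives $ss'\in k_0$.

Scaling by $A'$ removes the smallness assumption. Hence $VV'=k_0$ and $V$ is a $k_0$-line. By symmetry, so is $V'$. By (4), the field is the same for all pairs in a block. Call it $k_B$.

There is consequently a diagonal matrix $d$ with $V_{ij}=k_Bd_i/d_j$, so that
$$S=d\Big(\prod_B\mathrm{SL}_\ell(k_B)\Big)d^{-1}.$$
With $h=d^{-1}y$, we get
$$\mathcal Zh\cap G=ASy=A\Sigma y=C\Delta$$
for a compact set $C$. Thus $Z=A\Sigma x$ is compact. A compact set $C'\subset G$ meets $\mathcal Zh\gamma$ only if the coset $\Delta\gamma$ meets $C^{-1}C'$, which happens for finitely many cosets. So $Z$ is an apwenian set, and it carries the measure.

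**Step 4: countability.** The group $\Sigma=A'S$ is compactly generated, so $\Delta$ is finitely generated. There are only countably many such subgroups of $\Gamma$. It therefore suffices to show that $\Delta$ determines $Z$. We claim that
$$\mathcal Zh\cap G=\{y'\in G:\ Ay'\text{ is relatively compact in }G/\Delta\}.$$
The inclusion $\subset$ was just proved.

Let $y'$ belong to the right side and fix $i$. Choose $c_\nu\in A$ which, divided by their $i$-th entries, converge to $E_{ii}$. There are $\omega_\nu$ in a compact subset of $G$ with $\omega_\nu c_\nu y'h^{-1}\in\mathcal Z$. After the same division, a subsequence converges to a rank-one matrix $\omega E_{ii}y'h^{-1}$. Its nonzero rows lie in the block $B\ni i$ and are proportional to the $i$-th row of $y'h^{-1}$. Being a multiple of a row over $k_B$ is a closed condition. Hence $y'h^{-1}\in\mathcal Z$. ∎

Now average $\mu_\infty$ over the compact group $A/\langle a,g,J\rangle$. By (3), the result is a compactly supported $A$-invariant measure of positive entropy. A positive proportion of its ergodic components therefore have positive entropy. Since apwenian sets are $A$-invariant, Proposition 4 gives an apwenian set $Z$ with
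$$\mu_\infty(Z)>0.\tag{5}$$
We will show that this is impossible.

## 5. Geometry near a sheet

In this section we work in one block. Let $k_0\subset k$ be an infinite closed subfield, and let $\mathcal Z\subset\mathrm{GL}_\ell(k)$ be the set of products $d\omega$ with $d$ diagonal and $\omega\in\mathrm{GL}_\ell(k_0)$. Put
$$\eta(y)=\min\bigl(1,\ \inf\{\|\xi\|:y\in(1+\xi)\mathcal Z\}\bigr).$$
This is unchanged when $y$ is multiplied on the left by a diagonal matrix with entries of absolute value one. Below, $O(\rho)$ denotes a quantity of norm at most $\rho$, with no implied constant.

**Lemma 5.** *Suppose that $y=(1+\xi)d\omega$ with $\|\xi\|<1$, and put $V_{ij}=k_0d_i/d_j$. Then*
$$\eta(y)=\max_{i\ne j}\eta_{ij},\qquad\text{where}\quad \eta_{ij}=\operatorname{dist}\Big(\frac{\xi_{ij}}{1+\xi_{ii}},V_{ij}\Big).$$

*Proof.* We may assume that $\omega=1$ and, after scaling the rows, that all $\xi_{ii}=0$.

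Let $\zeta$ have zero diagonal, with $\zeta_{ij}$ a point of $V_{ij}$ nearest to $\xi_{ij}$. Then $(1+\zeta)d\in\mathcal Z$, and so $\eta(y)\le\|\xi-\zeta\|=\max\eta_{ij}$.

Conversely, let $y=(1+\xi')z$ with $z\in\mathcal Z$ and $\|\xi'\|<1$. Then $zd^{-1}=1+\xi+O(\|\xi'\|)$. The ratio of its $(i,j)$ entry to its $(i,i)$ entry lies in $V_{ij}$. Hence $\eta_{ij}\le\|\xi'\|$. ∎

Let $g$ be diagonal with $|g_1|>\dots>|g_\ell|$ and $|g_1/g_\ell|\le q^\lambda$. Fix an integer $M\ge1$ and put $\theta=q^{-M}$. If $\|\xi\|<q^{-2\lambda M}$, Lemma 5 gives
$$\eta(g^ey)=\max_{i\neq j}|g_i/g_j|^e\,\eta_{ij}\qquad(0\le e\le2M).\tag{6}$$

Call $y$ *incoming* if $0<\eta(y)<q^{-2\lambda M}$ and $\eta(g^My)\le\eta(y)$. By (6), every representation of an incoming $y$ with $\|\xi\|<q^{-2\lambda M}$ satisfies
$$\operatorname{dist}(\xi_{ij},V_{ij})\le\theta\|\xi\|\qquad(i<j).\tag{7}$$

The next lemma shows that three points on an orbit of $u_{1\ell}(k)$ can rarely all be incoming.

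**Lemma 6.** *Let $y_0,y_1,y_2$ be incoming, with $\eta:=\eta(y_0)\ge\eta(y_1),\eta(y_2)$. Suppose that*
$$y_\nu=(1+O(\theta\eta))\,u_{1\ell}(s_\nu)\,y_0\qquad(\nu=1,2),$$
*and that $|s_1|$, $|s_2|$ and $|s_1-s_2|$ lie strictly between $\sqrt\theta$ and $1$. Then*
$$0<\operatorname{dist}(s_1/s_2,k_0)\le\eta/\theta .$$

*Proof.* Note that $\eta<\theta$. Write $y_0=(1+\xi)d\omega$ with $\|\xi\|=\eta$. Changing $d$, we may assume that $\xi$ has zero diagonal.

By (7), there is a strictly upper triangular $\zeta$, with $\zeta_{ij}\in V_{ij}$, that agrees with the upper part of $\xi$ up to $O(\theta\eta)$. Since $(1+\zeta)d\in d\,\mathrm{GL}_\ell(k_0)$, we can absorb $1+\zeta$ into $\omega$. So we may assume that $\xi$ is strictly lower triangular up to $O(\theta\eta)$.

Apply Lemma 5 to $y_\nu=(1+s_\nu E_{1\ell}+O(\eta))d\omega$. Since $\eta(y_\nu)\le\eta$, we get
$$s_\nu=\sigma_\nu+\tau_\nu,\qquad\sigma_\nu\in V_{1\ell},\quad|\tau_\nu|\le\eta .$$
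Then $|\sigma_\nu|=|s_\nu|$ and $|s_1/s_2-\sigma_1/\sigma_2|\le\eta/\theta$. This proves the upper bound.

Since $u_{1\ell}(\sigma_\nu)d\in d\,\mathrm{GL}_\ell(k_0)$, we can write $y_\nu=(1+\xi^{(\nu)})d\omega_\nu$, where
$$\xi^{(\nu)}=\tau_\nu E_{1\ell}+u_{1\ell}(\sigma_\nu)\,\xi\,u_{1\ell}(-\sigma_\nu)+O(\theta\eta).$$
This matrix has norm at most $\eta$, so (7) applies to it.

If $\ell=3$, its $(1,2)$ and $(2,3)$ entries are $\sigma_\nu\xi_{32}$ and $-\sigma_\nu\xi_{21}$, up to $O(\theta\eta)$. Also $V_{12}=\sigma_\nu V_{32}$ and $V_{23}=\sigma_\nu V_{21}$. Hence
$$\operatorname{dist}(\xi_{32},V_{32}),\ \operatorname{dist}(\xi_{21},V_{21})\le\theta\eta/|s_\nu|<\eta.$$
For both values of $\ell$, Lemma 5 now forces
$$\operatorname{dist}(\xi_{\ell1},V_{\ell1})=\eta.\tag{8}$$
The $(1,\ell)$ entry of $\xi^{(\nu)}$ gives
$$\operatorname{dist}(\tau_\nu-\sigma_\nu^2\xi_{\ell1},V_{1\ell})\le\theta\eta.\tag{9}$$

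Suppose that $\kappa=s_1/s_2$ lies in $k_0$. By symmetry we may assume $|\kappa|\le1$. We have $\tau_1-\kappa\tau_2=\kappa\sigma_2-\sigma_1\in V_{1\ell}$, so (9) gives
$$\operatorname{dist}\bigl((\sigma_1^2-\kappa\sigma_2^2)\xi_{\ell1},V_{1\ell}\bigr)\le\theta\eta .$$
The factor $\sigma_1^2-\kappa\sigma_2^2$ lies in $k_0(d_1/d_\ell)^2$. It equals $s_1(s_1-s_2)+O(\eta)$, so its absolute value exceeds $\theta$. By (8), the left side then exceeds $\theta\eta$. This contradiction proves the lower bound, since $k_0$ is closed. ∎

## 6. Apwenian sets repel the measures $\mu_r$

**Proposition 7.** *Every apwenian set $Z$ satisfies $\mu_\infty(Z)=0$.*

*Proof.* For a sheet $\mathcal S=\mathcal Zh\gamma$ and $y\in G$, let $y_{\mathcal S,B}$ be the $B$-block of $y(h\gamma)^{-1}$. We apply §5 to it with $k_0=k_B$, ordering the indices by decreasing exponent of $g$. Let $\lambda$ be the largest difference between exponents of $g$. Put
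$$\rho_{\mathcal S}(y)=-\log_q\max_B\eta(y_{\mathcal S,B})\in[0,\infty].$$
Multiplying $y$ by $g$ changes $\rho_{\mathcal S}$ by at most $\lambda$.

For an integer $e\ge1$, we have $\rho_{\mathcal S}(y)\ge e$ exactly when $K_ey$ meets $\mathcal S$. (A diagonal factor close to $1$ corrects the determinant.) Since $Z$ is compact and the sheets are locally finite, there is $N_0$ such that each set $K_1y$ meets at most $N_0$ sheets.

Fix integers $M\ge1$ and $R\ge2\lambda M$. Let $E_B$ be the set of $y\Gamma$ for which some sheet $\mathcal S$ has $\rho_{\mathcal S}(y)>R$ and $y_{\mathcal S,B}$ incoming. Put $E=\bigcup_BE_B$.

**Step 1: mass on $Z$ requires incoming points.** We claim that
$$\mu_\infty(Z)\le(2\lambda N_0+1)\sup_{r\ge0}\mu_r(E).\tag{10}$$
The constant here does not depend on $M$ or $R$.

Define
$$f(y\Gamma)=\sum_{\mathcal S}\max\bigl(\rho_{\mathcal S}(y)-R-2\lambda M,\ 0\bigr),\qquad W=K_{R+2\lambda M+M}Z .$$
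Every lattice in $\operatorname{supp}\mu_r$ contains $g^rv$, which $A$ can contract to zero. Such a lattice has an unbounded $A$-orbit, so it is not in $Z$. Hence $f$ is bounded on the compact set $\operatorname{supp}\mu_r$.

Let $x=y\Gamma\notin Z$. Sheets with $\rho_{\mathcal S}(y)\le R$ contribute to neither $f(x)$ nor $f(g^{2M}x)$. There are at most $N_0$ other sheets, and the contribution of each increases by at most $2\lambda M$.

Suppose moreover that $x\notin E$, and let $\rho_{\mathcal S}(y)>R$. The block with the largest $\eta$ is not incoming. So at $e=M$, the maximum in (6) exceeds its value at $e=0$, and it is attained at a pair $i<j$. It follows that
$$\rho_{\mathcal S}(g^{2M}y)\le\rho_{\mathcal S}(y)-M.$$

Combining these observations gives
$$f(g^{2M}x)-f(x)\le-M\,\mathbf 1_W(x)+(2\lambda N_0+1)M\,\mathbf 1_E(x).$$
Integrate against $\mu_r$ and sum over $0\le r<L$. The left side telescopes, and is at least $-\sum_{r<2M}\int f\,d\mu_r$. Divide by $L$ and pass to the limit defining $\mu_\infty$. Since $W$ is an open neighbourhood of $Z$, this proves (10).

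**Step 2: incoming points are rare.** Fix a block $B$ and apply Lemma 3 with $N=2N_0+1$. Write $x=y\Gamma$ and $y_\nu=w_\nu u(s_\nu)y$. The factors $\delta_\nu$ affect neither $\eta$ nor the property of being incoming.

Suppose that all the $x_\nu$ lie in $E_B$. Since all the $y_\nu$ lie in $K_1y$, three of them satisfy the definition of $E_B$ with the same sheet $\mathcal S$. Relabel these as $y_0,y_1,y_2$, so that $\eta=\eta((y_0)_{\mathcal S,B})$ is the largest of the three values. Then $\eta<q^{-R}$ and
$$y_\nu=w_\nu w_0^{-1}\,u(s_\nu-s_0)\,y_0 .$$

To apply Lemma 6 we need $\|w_\nu w_0^{-1}-1\|\le\theta\eta$. Only the second alternative of Lemma 3(b) requires an argument. In that case there is a single block, so $\eta=q^{-\rho}$ with $\rho=\rho_{\mathcal S}(y_0)$.

Multiplication by $[1,-2,1]$ changes $\rho_{\mathcal S}$ by at most $3$. So for $e=\lceil\rho/3\rceil-1$, the lattice $[1,-2,1]^ey_0\Gamma$ lies in the compact set $K_1Z$. It contains a vector of norm $q^{r-2e}$. Hence $r-2e$ is bounded below in terms of $Z$ alone, which gives
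$$q^{-3r}\le C_Z\,\eta^2 .$$
The required bound therefore holds for all $r$, provided $C_Zq^{-R}\le\theta$.

For such $R$, Lemma 3(a) and Lemma 6 give
$$\begin{aligned}
\mu_r(E_B)^N\le{}&\Pr\Bigl(|s_i-s_j|\le q^{-M/2}\text{ for some }i\ne j\Bigr)\\
&+\Pr\Bigl(0<\operatorname{dist}\Bigl(\frac{s_i-s_\nu}{s_j-s_\nu},k_B\Bigr)\le q^{M-R}\text{ for some distinct }i,j,\nu\Bigr).
\end{aligned}$$
The law of $(s_1,\dots,s_N)$ does not depend on $r$, $M$ or $R$. The first probability tends to $0$ as $M\to\infty$, because the $s_i$ are almost surely distinct. For fixed $M$, the second tends to $0$ as $R\to\infty$, because the events decrease to the empty set.

So $\sup_r\mu_r(E)$ can be made arbitrarily small, and (10) gives $\mu_\infty(Z)=0$. ∎

Proposition 7 contradicts (5). This proves Theorem 1. ∎

## References

[AB] F. Adiceam, D. Badziahin, *On the $P(t)$-adic Littlewood conjecture in characteristics $\ell\equiv3\pmod 4$*, Adv. Math. 503 (2026), 111213.

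[ANL] F. Adiceam, E. Nesharim, F. Lunnon, *On the $t$-adic Littlewood conjecture*, Duke Math. J. 170 (2021), 2371–2419.

[BPZ] D. Badziahin, V. Pavlenkov, E. Zorin, *Positive logarithmic Hausdorff measures of exceptional sets for the $p$-adic and $t$-adic Littlewood conjectures*, arXiv:2608.22078.

[BS] L. Baum, M. Sweet, *Badly approximable power series in characteristic 2*, Ann. of Math. 105 (1977), 573–580.

[CS] J. W. S. Cassels, H. P. F. Swinnerton-Dyer, *On the product of three homogeneous linear forms and indefinite ternary quadratic forms*, Philos. Trans. Roy. Soc. London A 248 (1955), 73–96.

[EK] M. Einsiedler, D. Kleinbock, *Measure rigidity and $p$-adic Littlewood-type problems*, Compos. Math. 143 (2007), 689–702.

[EKL] M. Einsiedler, A. Katok, E. Lindenstrauss, *Invariant measures and the set of exceptions to Littlewood's conjecture*, Ann. of Math. 164 (2006), 513–560.

[ELM] M. Einsiedler, E. Lindenstrauss, A. Mohammadi, *Diagonal actions in positive characteristic*, Duke Math. J. 169 (2020), 117–175.

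[GHW] Y.-J. Guo, G.-N. Han, W. Wu, *Criteria for apwenian sequences*, Adv. Math. 389 (2021).

[GR] S. Garrett, S. Robertson, *Counterexamples to the $p(t)$-adic Littlewood conjecture over small finite fields*, arXiv:2405.14454.

[HS] Q. Huang, R. Shi, *Bounded diagonal orbits in homogeneous spaces over function fields*, arXiv:2504.17644.

[LN] R. Lidl, H. Niederreiter, *Finite Fields*, 2nd ed., Cambridge University Press, 1997.

[LS] L. Lai, J. Sprang, *On the $P(t)$-adic Littlewood conjecture in odd characteristics*, arXiv:2606.00633.

[M] G. Margulis, *Problems and conjectures in rigidity theory*, in Mathematics: Frontiers and Perspectives, Amer. Math. Soc., 2000, 161–174.

[W] G. Willis, *The structure of totally disconnected, locally compact groups*, Math. Ann. 300 (1994), 341–363.
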